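\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lifespan}{LifeSpan}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Life-span of small solutions to the nonlinear elastic\\ wave equation with non-symmetric data}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\footnotesize {\bf Abstract.}
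We study the breakdown of small solutions to the equations of isotropic elastodynamics
\[
\begin{cases}
\pa_t^2u-\dv S(\nabla u)=0, & (x,t)\in\R^N\times(0,T),\\
u(x,0)=\ep f(x),\quad \pa_tu(x,0)=\ep g(x), & x\in\R^N,
\end{cases}
\]
where $N=2,3$, the pressure waves are genuinely nonlinear, and $f,g$ are smooth and compactly supported. Let $T_\ep$ be the maximal time for which the solution is smooth and $|\nabla u|$ stays below a fixed constant of the material. Unless both $f$ and $g$ are divergence free, we prove that $\limsup\ep\log T_\ep\le\tau_*$ for $N=3$ and $\limsup2\ep\sqrt{T_\ep}\le\tau_*$ for $N=2$, where $\tau_*<\infty$ is the breaking time of the Burgers equation for the pressure wave. This is the bound predicted by the theory of John and H\"ormander. No symmetry, sign or nondegeneracy condition is placed on the data. The proof adapts the method of outgoing test functions of Zhou--Han and Ikeda--Sobajima.
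}
\end{quote}

\section{Introduction}

We ask how long a small disturbance of an elastic medium can stay smooth. The displacement $u(x,t)\in\R^N$ solves
\begin{equation}\label{ew}
\begin{cases}
\pa_t^2u-\dv S(\nabla u)=0, & (x,t)\in\R^N\times(0,T),\\
u(x,0)=\ep f(x),\quad \pa_tu(x,0)=\ep g(x), & x\in\R^N,
\end{cases}
\end{equation}
where $N\in\{2,3\}$, $\ep>0$ is small, and $f,g\in C_0^\infty(\R^N;\R^N)$ are supported in $\{|x|\le R\}$. Here $(\nabla u)_{ij}=\pa_ju_i$, $(\dv S)_i=\sum_j\pa_jS_{ij}$, and $S=DW$. The stored energy $W$ is a smooth function near the zero matrix such that, for some $0<c<1$,
\begin{equation}\label{W}
\begin{gathered}
W(OGO^T)=W(G)\quad\text{for all orthogonal }O,\\
W(G)=W_2(G)+O(|G|^3),\qquad W_2(G)=\frac{c^2}{2}|G|^2+\frac{1-c^2}{2}(\tr G)^2 .
\end{gathered}
\end{equation}
Every homogeneous isotropic hyperelastic material whose pressure waves are faster than its shear waves can be put in this form. One chooses the unit of time, and subtracts from $W$ a constant and multiples of the null Lagrangians $\tr G$ and $(\tr G)^2-\tr(G^2)$. We assume genuine nonlinearity:
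\begin{equation}\label{kappa}
\kappa:=\frac12\frac{d^3}{ds^3}W(s\,\omega\otimes\omega)\Big|_{s=0}\neq0 .
\end{equation}
By \eqref{W}, $\kappa$ does not depend on the unit vector $\omega$.

For a scalar quasilinear wave equation, John \cite{J87} and H\"ormander \cite{H87} bounded the lifespan from below by the breaking time of a Burgers equation whose initial value comes from the radiation field of the data. Alinhac \cite{A99} proved that this bound is exact under a nondegeneracy condition on the radiation field. Shock formation without that condition is due to Christodoulou \cite{C07} and Speck \cite{Sp16}; see Klainerman--Wang--Yang--Yu \cite{KWYY} for all small compactly supported irrotational flows. These proofs use coordinates adapted to a single family of characteristic cones.

The system \eqref{ew} has two such families. Let $N=3$. John \cite{J84} proved that small radial solutions, which carry no shear wave, blow up under \eqref{kappa}. For general data, John \cite{J88} and Klainerman--Sideris \cite{KS96} proved existence up to a time $\exp(C^{-1}\ep^{-1})$, and Kubo \cite{K12} obtained an explicit lower bound of John--H\"ormander type. If $\kappa=0$, small solutions for isotropic hyperelastic materials are global, by Agemi \cite{Ag00} and Sideris \cite{S00}.

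Less is known about upper bounds without radial symmetry. Tahvildar-Zadeh \cite{TZ98} treated large data, and An--Chen--Yin \cite{ACY} proved shock formation for plane waves. The closest earlier work is that of Jin--Zhou \cite{JZ}, who used an exponential test function to prove blowup for a class of small data singled out by integral conditions. To our knowledge it has remained open whether a general small disturbance breaks down by the time which the Burgers equation predicts. Our purpose is to prove that it does, in two and three dimensions.

We begin with the class of solutions. Let $\delta_0>0$ be the constant in Lemma \ref{lem:convex} below, which depends only on $W$. A \emph{small solution} on $[0,T]$ is a solution $u\in C^\infty(\R^N\times[0,T])$ of \eqref{ew} with $|\nabla u|\le\delta_0$. We write $\pa=(\pa_t,\nabla)$ and
\[
Lu=\pa_t^2u-c^2\Delta u-(1-c^2)\nabla\dv u,
\]
and $u_0$ denotes the solution of $Lu_0=0$ with data $(f,g)$.

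\begin{proposition}\label{prop:solve}
{\bf (i)} A small solution is unique. It vanishes for $|x|\ge R+t$, and $\|\pa u(t)\|_{L^2}\le C\ep$ with $C$ independent of $t$ and $\ep$.

\noindent{\bf (ii)} For fixed $T$ and sufficiently small $\ep$ there is a small solution $u_\ep$ on $[0,T]$, and $\ep^{-1}u_\ep\to u_0$ in $C^\infty(\R^N\times[0,T])$ as $\ep\to0$.
\end{proposition}

\begin{definition}\label{def:life}
$\lifespan(u_\ep)$ is the supremum of those $T$ for which \eqref{ew} has a small solution on $[0,T]$.
\end{definition}

\begin{definition}
Put $m=\frac{N-1}{2}$. The function $\dv u_0$ solves the scalar wave equation with speed one. Let
\[
w_0(\sigma,\omega)=\lim_{r\to\infty}r^{m}(\dv u_0)(r\omega,r-\sigma),\qquad(\sigma,\omega)\in\R\times S^{N-1},
\]
be its radiation field, and set
\[
\Lambda=-\kappa\,\pa_\sigma w_0,\qquad \tau_*=\frac{1}{\sup\Lambda}.
\]
\end{definition}

The following facts are classical (see \cite[Section 6.2]{H97}). The function $w_0$ is smooth and vanishes for $\sigma\ge R$. Both $w_0$ and $\pa_\sigma w_0$ tend to zero uniformly as $\sigma\to-\infty$. Finally, $w_0\equiv0$ only if $\dv f=\dv g=0$. For $N=3$,
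\[
w_0(\sigma,\omega)=\frac1{4\pi}\int_{x\cdot\omega=\sigma}\dv g\,dS-\frac1{4\pi}\pa_\sigma\int_{x\cdot\omega=\sigma}\dv f\,dS .
\]
A monotone function of $\sigma$ which vanishes at both ends is zero. Hence $0<\tau_*<\infty$ whenever $w_0\not\equiv0$. This number is the breaking time of $\pa_\tau w+\kappa w\pa_\sigma w=0$ with initial value $w_0$.

Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{W} and \eqref{kappa}. Let $f,g\in C_0^\infty(\R^N;\R^N)$ satisfy $(\dv f,\dv g)\not\equiv(0,0)$. Then $\lifespan(u_\ep)<\infty$ for all sufficiently small $\ep>0$, and
\begin{align*}
\limsup_{\ep\to0}\ \ep\log\lifespan(u_\ep)&\le\tau_*\qquad\text{if }N=3,\\
\limsup_{\ep\to0}\ 2\ep\sqrt{\lifespan(u_\ep)}&\le\tau_*\qquad\text{if }N=2.
\end{align*}
\end{theorem}

\begin{remark}
Since $W$ is prescribed only near $G=0$, Definition \ref{def:life} restricts the strain. By the usual continuation principle, up to the time $\lifespan(u_\ep)$ either $\sup|\pa\nabla u_\ep|=\infty$ or $\sup|\nabla u_\ep|=\delta_0$. In the second case, Proposition \ref{prop:solve} and the inequality
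\[
\|G\|_{L^\infty}^{N+2}\le C\|G\|_{L^2}^2\|\nabla G\|_{L^\infty}^N
\]
give $\sup|\nabla^2u_\ep|\ge C^{-1}\ep^{-2/N}$. We do not exclude the second case, and we do not describe the singularity. In this respect the scalar theorems quoted above say more than Theorem \ref{main}.
\end{remark}

\begin{remark}
For $N=3$, Theorem \ref{main} and \cite{J88,KS96} show that $\log\lifespan(u_\ep)$ is exactly of order $\ep^{-1}$ for every pair $(f,g)$ with a nonzero pressure wave. The theorem is the upper counterpart of the explicit lower bound in \cite{K12}. No lower bound is used or proved here. Divergence free data, for which $\tau_*=\infty$, are not covered.
\end{remark}

\begin{remark}
Following Zhou--Han \cite{ZH14}, Ikeda--Sobajima \cite{IS} estimate the lifespan of semilinear waves by pairing the solution with a family of positive solutions $\Phi_\beta$ of the adjoint linear equation and then choosing the parameter. In the undamped case, and for $\beta>m$, $\Phi_\beta$ is comparable near the cone to the outgoing wave $t^{-m}(2+t-|x|)^{m-\beta}$, whose profile is convex. We pair $u$ with the gradient of an outgoing wave with a convex profile, so that the nonlinear stress is tested against a Hessian whose leading part is nonnegative. The free parameter is now a small correction of the speed of that wave.

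The resulting differential inequality bounds the profile of $u$ by the Hopf--Lax formula, that is, by the solution of the asymptotic equation which contains a shock. On the other hand, ahead of a characteristic surface a smooth solution must follow the classical profile. Soon after $\tau_*$ these two facts are incompatible. We never estimate high derivatives at the point where the wave first breaks.

Other borrowed ideas are the following. Playing an averaged quantity against the speed of propagation goes back to Sideris \cite{S85}; see also \cite{S26}. The use of the energy flux through cones is in the spirit of Alinhac \cite{A01}. Lemma \ref{lem:ahead} is a localized form of the approximation argument of \cite{J87,H87}, with the rotation fields used in \cite{KS96}.
\end{remark}

Section 2 contains an inequality for the stored energy and the proof of Proposition \ref{prop:solve}. In Section 3 we construct the test functions and the approximate solutions. Theorem \ref{main} is proved in Section 4.

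\section{Local solvability of the elastic wave equation}

Replacing $u$ by $-u$ and $W(G)$ by $W(-G)$ changes the signs of $\kappa$ and $w_0$ and preserves $\tau_*$. We therefore assume from now on that $\kappa>0$.

\subsection{Structure of the nonlinearity}

Write $G:H=\sum G_{ij}H_{ij}$, $S_0=DW_2$ and $\cN=S-S_0$. The equation becomes
\[
Lu=\dv\cN(\nabla u).
\]
For a unit vector $\omega$ put $E=\omega\otimes\omega$, and define the matrix $M=M(\omega)$ by
\[
M:H=\tfrac12D^3W(0)[E,E,H].
\]

\begin{lemma}\label{lem:alg}
{\bf (i)} $\cN(sE)=s^2M+O(|s|^3)$, $M:E=\kappa$ and $M\omega=\kappa\omega$.

\noindent{\bf (ii)} The quadratic form $p(G)=W_2(G)-\frac12|S_0(G)\omega|^2$ is nonnegative, and it vanishes exactly on $\R E$.

\noindent{\bf (iii)} Let $\lambda(G,\nu)=\max_{|\xi|=1}D^2W(G)[\xi\otimes\nu,\xi\otimes\nu]$. For $(G,\nu)$ near $(0,\omega)$,
\[
\lambda(G,\nu)=|\nu|^2+2M:G+O\big(|G|^2+|G|\,|\nu-\omega|\big).
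\]
\end{lemma}

\begin{proof}
{\bf (i)} The first two statements follow from the definitions. The orthogonal matrix $O=2E-I$ satisfies $OEO^T=E$, so it commutes with $M$ by \eqref{W}. Thus $M\omega$ is fixed by $O$. It is therefore a multiple of $\omega$, and the factor is $M:E$.

{\bf (ii)} With $\xi=S_0(G)\omega$, expanding the square gives
\[
p(G)=W_2(G-\xi\otimes\omega)+\frac{1-c^2}{2}\big(|\xi|^2-(\xi\cdot\omega)^2\big).
\]
So $p\ge0$, and $p(G)=0$ forces $G\in\R E$. Since $S_0(E)\omega=\omega$, we have $p(E)=0$.

{\bf (iii)} At $G=0$ the form is $c^2|\nu|^2|\xi|^2+(1-c^2)(\xi\cdot\nu)^2$. Its largest eigenvalue $|\nu|^2$ is simple, with eigenvector $\nu$. Hence $\lambda$ is smooth near $(0,\omega)$, and its derivative in $G$ at that point is $D^3W(0)[E,E,\cdot]=2M$.
\end{proof}

The stress $\cN(G):E$ has no sign. The next lemma corrects this by adding a multiple of
\[
\mathcal F(v,G)=\tfrac12|v|^2+W(G)+v\cdot S(G)\omega,
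\]
the flux of energy through a surface with normal $\omega$ which moves with speed one.

\begin{lemma}\label{lem:convex}
There are positive constants $\delta_0,K,C$, depending only on $W$, such that $D^2W(G)$ is positive definite for $|G|\le2\delta_0$ and
\[
\cN(G):E+K\mathcal F(v,G)\ge2s\,M:G-\kappa s^2-C|s|^3
\]
for all $|G|\le\delta_0$, $|s|\le\delta_0$, $v\in\R^N$ and $\omega\in S^{N-1}$.
\end{lemma}

\begin{proof}
Minimizing over $v$ gives
\[
\mathcal F(v,G)\ge W(G)-\tfrac12|S(G)\omega|^2=p(G)+O(|G|^3).
\]
Also $\cN(G):E=q(G)+O(|G|^3)$, where $q(G)=\frac12D^3W(0)[G,G,E]$. On the unit sphere of matrices, $q$ is positive near $\pm E$ because $q(E)=\kappa>0$, and $p$ has a positive lower bound elsewhere. So for large $K$ the form $P=q+Kp$ satisfies $P(G)\ge c_0|G|^2$ with $c_0>0$. By \eqref{W} the constants do not depend on $\omega$.

Since $p\ge0$ and $p(E)=0$, we have $p(G-sE)=p(G)$. Therefore
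\[
P(G)=P(G-sE)+2s\,M:G-\kappa s^2 .
\]
The cubic errors are at most
\[
C|G|^3\le4C|G-sE|^3+4C|s|^3\le8C\delta_0|G-sE|^2+4C|s|^3 .
\]
It remains to take $\delta_0$ so small that $8C\delta_0\le c_0$ and that $D^2W(G)>0$ for $|G|\le2\delta_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:solve}}

On a compact set a smooth solution satisfies $|Lu|\le C|\nabla u|$. By Lemma \ref{lem:alg} {\bf (ii)},
\[
\tfrac12|v|^2+W_2(G)+v\cdot S_0(G)\omega\ge0 .
\]
So the energy inequality for $L$ holds in backward cones of speed one, and Gronwall's lemma gives $u=0$ for $|x|\ge R+t$. The density $\eta=\frac12|\pa_tu|^2+W(\nabla u)$ is comparable to $|\pa u|^2$ and satisfies
\begin{equation}\label{energy}
\pa_t\eta=\dv\big(S(\nabla u)^T\pa_tu\big).
\end{equation}
This gives the $L^2$ bound. Uniqueness follows from the energy estimate for a difference of two solutions, since $D^2W$ is positive definite.

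The equation for $u/\ep$ depends smoothly on $\ep$ and is $Lu=0$ at $\ep=0$. So {\bf (ii)} is a case of the classical theorem on existence and continuous dependence for quasilinear hyperbolic systems \cite{HKM}. \qed

\section{Special solutions near the pressure front}

We write $r=|x|$, $\omega=x/r$ and $\sigma=r-t$. Fix $\tau_1>0$. For a large initial time $t_0$ and $0<\ep\le1/t_0$, define the slow time $\tau(t)$ and the final time $t_1$ by
\[
\tau(t)=\ep\int_{t_0}^ts^{-m}\,ds,\qquad \tau(t_1)=\tau_1 .
\]
Thus $\tau=\ep\log(t/t_0)$ for $N=3$ and $\tau=2\ep(\sqrt t-\sqrt{t_0})$ for $N=2$. In both cases
\begin{equation}\label{slow}
\dot\tau=\ep t^{-m}\le Ct^{-1},\qquad|\ddot\tau|\le Ct^{-2}\qquad(t_0\le t\le t_1).
\end{equation}
From now on all constants are independent of $\ep$, $t_0$ and $t$. We work in shells where $\sigma$ is bounded. There $r/t=1+O(t^{-1})$, and the volume at time $t$ is $O(t^{2m})$.

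Let $\Gamma$ stand for the fields $\pa_j$ and $x_i\pa_j-x_j\pa_i$. We write $\varphi=\cO(k(t))$ if $|\pa_t^j\Gamma^\alpha\varphi|\le C_{j,\alpha}k(t)$ for all $j$ and $\alpha$. On vector valued functions we also use the fields $Z$, which are the $\pa_j$ and the operators $u\mapsto(\Xi x\cdot\nabla)u-\Xi u$, where $\Xi$ runs through a basis of the skew-symmetric matrices. The fields $Z$ commute with $L$, and they define the same Sobolev norms as the fields $\Gamma$.

Consider a shell $D=\{h(\omega)\le\sigma\le R+1\}$, where $h\le R$ lies in a bounded subset of $C^2(S^{N-1})$. For large $t$, and for $\varphi$ vanishing where $\sigma\ge R$, we have
\begin{equation}\label{sob}
\|\varphi\|_{L^\infty(D)}\le Ct^{-m}\sum_{|\alpha|\le2}\|\Gamma^\alpha\varphi\|_{L^2(D)},\qquad
\|\varphi\|_{L^2(D)}\le C\|\nabla\varphi\|_{L^2(D)} .
\end{equation}
These are the Sobolev and Poincar\'e inequalities in the variables $(\sigma,\omega)$, since $dx=r^{2m}d\sigma\,d\omega$.

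\begin{lemma}\label{lem:wave}
Let $F(\tau,\sigma,\omega)$ be smooth on a compact set, and let $\psi=r^{-m}F(\tau(t),r-t,\omega)$ on the corresponding region. Then
\begin{align*}
\nabla\psi&=r^{-m}F_\sigma\,\omega+\cO(t^{-m-1}), &
\pa_t\psi&=-r^{-m}F_\sigma+\cO(t^{-m-1}),\\
\nabla^2\psi&=r^{-m}F_{\sigma\sigma}E+\cO(t^{-m-1}), &
\pa_t\nabla\psi&=-r^{-m}F_{\sigma\sigma}\,\omega+\cO(t^{-m-1}).
\end{align*}
Moreover, with $\Box=\pa_t^2-\Delta$, we have $L\nabla\psi=\nabla\Box\psi$ and
\[
\Box\psi=-2\dot\tau\,r^{-m}F_{\tau\sigma}+\cO(t^{-m-2}).
\]
\end{lemma}

\begin{proof}
A derivative falling on $r^{-m}$, on $\omega$ or on $\tau(t)$ gains a factor $t^{-1}$, by \eqref{slow}. This gives the first four formulas. The identity $L\nabla\psi=\nabla\Box\psi$ is immediate. For the last formula use
\begin{equation}\label{box}
\Box(r^{-m}\varphi)=r^{-m}\big(\pa_t^2-\pa_r^2-r^{-2}(\Delta_\omega-m(m-1))\big)\varphi
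\end{equation}
together with
\[
(\pa_t^2-\pa_r^2)F=-2\dot\tau F_{\tau\sigma}+\dot\tau^2F_{\tau\tau}+\ddot\tau F_\tau. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:free}
Put $\phi_0(\sigma,\omega)=-\int_\sigma^Rw_0(s,\omega)\,ds$. In every shell of bounded $\sigma$, for large $t$,
\[
u_0=r^{-m}\phi_0(\sigma,\omega)\,\omega+\cO(t^{-m-1}).
\]
\end{lemma}

\begin{proof}
The skew-symmetric part of $\nabla u_0$ solves the wave equation with speed $c<1$, so it vanishes in the shell for large $t$. There $\nabla\dv u_0=\Delta u_0$, and hence $\Box u_0=0$.

Conservation of energy for $\pa_t^jZ^\alpha u_0$ and \eqref{sob} give $U:=r^mu_0=\cO(1)$. By \eqref{box},
\[
(\pa_t-\pa_r)(\pa_t+\pa_r)U=\cO(t^{-2}).
\]
Integration along incoming rays, starting from $\sigma=R$, yields $(\pa_t+\pa_r)U=\cO(t^{-2})$. Therefore $U=U_\infty(\sigma,\omega)+\cO(t^{-1})$, with $U_\infty$ smooth and zero for $\sigma\ge R$.

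The limit of $r^m\nabla u_0$ is $\pa_\sigma U_\infty\otimes\omega$. This matrix is symmetric and has trace $w_0$. Hence $\pa_\sigma U_\infty=w_0\,\omega$.
\end{proof}

We now introduce the test functions.

\begin{definition}\label{def:test}
Let $b\in\R$ and $0\le\chi\in C_0^\infty(\R\times S^{N-1})$. Set
\[
\Theta(y,\omega)=\int_{-\infty}^y(y-s)\chi(s,\omega)\,ds,\qquad
\psi(x,t)=r^{-m}\Theta\big(\sigma-\kappa b\tau(t),\omega\big).
\]
The test function is $\nabla\psi$. We write $\chi_b=\chi(\sigma-\kappa b\tau(t),\omega)$.
\end{definition}

For large $t_0$ and $t_0\le t\le t_1$, the function $\psi$ is smooth, and $\sigma$ is bounded below on its support. Lemma \ref{lem:wave} gives, for $\sigma\le R+1$,
\begin{equation}\label{test}
\nabla^2\psi=r^{-m}\chi_bE+\cO(t^{-m-1}),\qquad
\Box\psi=2\kappa b\dot\tau\,r^{-m}\chi_b+\cO(t^{-m-2}).
\end{equation}

Next we construct the approximate solutions. Put
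\[
X(\tau,y,\omega)=y+\kappa\tau w_0(y,\omega),\qquad\text{so that}\qquad\pa_yX=1-\tau\Lambda(y,\omega).
\]
Suppose that $y_*<R$ satisfies
\begin{equation}\label{adm}
\tau_1\Lambda(y,\omega)<1\qquad\text{for all }y\ge y_*,\ \omega\in S^{N-1}.
\end{equation}
Then $\pa_yX$ has a positive lower bound for $y\ge y_*$ and $0\le\tau\le\tau_1$. So the formula
\begin{equation}\label{phi}
\phi\big(\tau,X(\tau,y,\omega),\omega\big)=\phi_0(y,\omega)+\frac{\kappa\tau}{2}w_0(y,\omega)^2
\end{equation}
defines a smooth function on $\{0\le\tau\le\tau_1,\ \sigma\ge X(\tau,y_*,\omega)\}$, which vanishes for $\sigma\ge R$. Differentiation of \eqref{phi} shows that $\phi_\sigma=w_0(y,\omega)$ and
\begin{equation}\label{HJ}
\phi_\tau+\frac\kappa2\phi_\sigma^2=0,\qquad\phi|_{\tau=0}=\phi_0 .
\end{equation}

\begin{lemma}\label{lem:approx}
Assume \eqref{adm}. On the region $\sigma\ge X(\tau(t),y_*,\omega)$ define
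\[
u_a=\ep\nabla\big(r^{-m}\Phi(\tau(t),r-t,\omega)\big),\qquad\Phi=-\int_\sigma^R\phi\,d\sigma' .
\]
Then, for large $t_0$,
\[
u_a=\ep r^{-m}\phi\,\omega+\cO(\ep t^{-m-1}),\qquad
\nabla u_a=\dot\tau\,\phi_\sigma E+\cO(t^{-2}),
\]
and the residual $\mathcal R=Lu_a-\dv\cN(\nabla u_a)$ is $\cO(\ep t^{-m-2})$.
\end{lemma}

\begin{proof}
The first two statements follow from Lemma \ref{lem:wave} and \eqref{slow}, as do
\[
Lu_a=-2\ep\dot\tau r^{-m}\phi_{\tau\sigma}\,\omega+\cO(\ep t^{-m-2}),\qquad
\nabla u_a=\ep r^{-m}\phi_\sigma E+\cO(\ep t^{-m-1}).
\]
By Lemma \ref{lem:alg} {\bf (i)} and \eqref{slow},
\[
\cN(\nabla u_a)=\ep\dot\tau r^{-m}\phi_\sigma^2M+\cO(\ep t^{-m-2}).
\]
Since $M\omega=\kappa\omega$, the divergence of this matrix is
\[
\ep\dot\tau r^{-m}\kappa\,\pa_\sigma(\phi_\sigma^2)\,\omega+\cO(\ep t^{-m-2}).
\]
The leading terms of $\mathcal R$ cancel by \eqref{HJ}.
\end{proof}

\section{Proof of the upper bound for the lifespan}

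\subsection{The differential inequality}

\begin{definition}
For a small solution $u$ on $[0,t_1]$ and $\psi$ as in Definition \ref{def:test}, put
\begin{align*}
Y(t)&=\int_{\R^N}\big(\pa_tu\cdot\nabla\psi-u\cdot\pa_t\nabla\psi\big)\,dx,\\
H(t)&=\int_{\R^N}\eta\;r^{-m}\Theta_y\big(\sigma-\kappa b\tau(t),\omega\big)\,dx .
\end{align*}
\end{definition}

The following lemma uses no bound for the second derivatives of $u$.

\begin{lemma}\label{lem:ineq}
If $t_0$ is large and $u$ is a small solution on $[0,t_1]$, then
\[
Y(t_1)\le Y(t_0)+\ep\kappa b^2\tau_1\iint\chi\,d\sigma\,d\omega+\frac{C\ep}{t_0}.
\]
\end{lemma}

\begin{proof}
All the integrands are supported in a fixed shell $\{-\ell\le\sigma\le R\}$. By Proposition \ref{prop:solve} and \eqref{sob}, the $L^2$ norms of $u$ and $\pa u$ over this shell are at most $C\ep$. Their $L^1$ norms are thus at most $C\ep t^m$. We also note that $\ep^2t^{-m-1}\le C\ep t^{-2}$ by \eqref{slow}.

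The equation, integration by parts and \eqref{test} give
\begin{align*}
Y'&=\int\big(Lu\cdot\nabla\psi-u\cdot L\nabla\psi\big)\,dx\\
&=-\int\cN(\nabla u):\nabla^2\psi\,dx+\int(\dv u)\,\Box\psi\,dx\\
&=\int r^{-m}\chi_b\big(-\cN(\nabla u):E+2\kappa b\dot\tau\dv u\big)\,dx+O(\ep t^{-2}).
\end{align*}
From \eqref{energy} and Lemma \ref{lem:wave}, applied to the weight in $H$, we obtain
\[
H'=-\int r^{-m}\chi_b\,\mathcal F(\pa_tu,\nabla u)\,dx+O(\ep t^{-2}).
\]
Put $s=b\dot\tau$. For large $t_0$ we have $|s|\le\delta_0$. Since $\chi_b\ge0$, Lemma \ref{lem:convex} yields
\[
(Y+KH)'\le\int r^{-m}\chi_b\Big(2s(\kappa I-M):\nabla u+\kappa s^2+C|s|^3\Big)\,dx+C\ep t^{-2}.
\]

We estimate the three terms of the integral. Because $(\kappa I-M)\omega=0$, the radial derivative of $\chi_b$ does not appear in the divergence of $r^{-m}\chi_b(\kappa I-M)$. This divergence is therefore $O(t^{-m-1})$. After integration by parts the first term is
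\[
O(\dot\tau\cdot t^{-m-1}\cdot\ep t^m)=O(\ep t^{-2}).
\]
Since $\dot\tau\,t^m=\ep$, the second term equals
\[
\kappa b^2\dot\tau^2\iint r^m\chi_b\,d\sigma\,d\omega=\ep\kappa b^2\dot\tau\iint\chi\,d\sigma\,d\omega+O(\ep t^{-2}).
\]
The third is $O(\ep\dot\tau^2)=O(\ep t^{-2})$. Hence
\[
(Y+KH)'\le\ep\kappa b^2\dot\tau\iint\chi\,d\sigma\,d\omega+C\ep t^{-2}.
\]
Integrate over $[t_0,t_1]$ and use $|H|\le C\ep^2t^{-m}\le C\ep/t_0$.
\end{proof}

\subsection{The solution ahead of a characteristic surface}

Condition \eqref{adm} concerns only the front part of the wave. It may hold although $\tau_1>\tau_*$.

\begin{lemma}\label{lem:ahead}
Assume \eqref{adm}, and let $y_*<y_1<R$. For every large $t_0$ there is $\ep_0(t_0)>0$ with the following property. If $\ep\le\ep_0(t_0)$ and $u$ is a small solution on $[0,t_1]$, then at $t=t_1$
\[
\|u-u_a\|_{L^2(D)}+\|\pa(u-u_a)\|_{L^2(D)}\le\frac{C\ep}{t_0},
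\]
where $D=\{X(\tau_1,y_1,\omega)\le\sigma\le R+1\}$.
\end{lemma}

\begin{proof}
{\bf (The domain)} Put $\mu=(y_1-y_*)/(2\tau_1)$ and
\[
h(\tau,\omega)=X\big(\tau,\,y_1-\mu(\tau_1-\tau),\,\omega\big).
\]
Since $\pa_yX$ has a positive lower bound, there is $\mu_0>0$ such that
\begin{equation}\label{fast}
h_\tau=\kappa\phi_\sigma(\tau,h,\omega)+\mu\,\pa_yX\ge\kappa\phi_\sigma(\tau,h,\omega)+\mu_0 .
\end{equation}
With a constant $a>0$ to be fixed below, let
\[
\varrho=r-t-h(\tau(t),\omega)+\frac at,\qquad D_t=\{\varrho\ge0,\ \sigma\le R+1\}.
\]
If $a/t_0$ is small, then $u_a$ is defined on $D_t$, and the constants below do not depend on $a$. Note that $D\subset D_{t_1}$.

Put $e=u-u_a$ and $\mathcal A=D^2W(\nabla u)$, and define
\[
\mathcal E(t)^2=\sum_{|\alpha|\le5}\int_{D_t}\Big(|\pa_tZ^\alpha e|^2+\mathcal A[\nabla Z^\alpha e,\nabla Z^\alpha e]\Big)\,dx .
\]
This is comparable to $\sum_{|\alpha|\le5}\|\pa Z^\alpha e\|_{L^2(D_t)}^2$. Lemmas \ref{lem:free} and \ref{lem:approx}, with \eqref{slow}, show that $\pa Z^\alpha(\ep u_0-u_a)=O(\ep t_0^{-m-1})$ on $D_{t_0}$ at $t=t_0$. Together with Proposition \ref{prop:solve} {\bf (ii)}, this gives
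\[
\mathcal E(t_0)\le C\ep/t_0\qquad\text{for }\ep\le\ep_0(t_0).
\]
Let $\theta\in(0,1]$, also to be fixed below. We work on an interval $[t_0,t']\subset[t_0,t_1]$ on which $\mathcal E\le\theta\ep$. There \eqref{sob} gives
\begin{equation}\label{point}
|\pa Z^\alpha e|\le C\theta\dot\tau\quad\text{on }D_t,\qquad|\alpha|\le3 .
\end{equation}

\smallskip
\noindent{\bf (Interior terms)} Write $\dv\cN(\nabla u)=B(\nabla u)\nabla^2u$, where $B$ is smooth and $B(0)=0$. Then
\[
Le=B(\nabla u)\nabla^2e+\big(B(\nabla u)-B(\nabla u_a)\big)\nabla^2u_a-\mathcal R .
\]
For $z=Z^\alpha e$ with $|\alpha|\le5$ it follows that
\[
\pa_t^2z-\dv(\mathcal A\nabla z)=Q_\alpha-Z^\alpha\mathcal R .
\]
Each term of $Q_\alpha$ is a bounded function times a product of at least two factors $\nabla Z^\beta e$ or $\nabla Z^\beta u_a$. At least one factor involves $e$. Those which involve $e$ have $|\beta|\le5$, and the orders $|\beta|$ add up to at most $6$. So at most one factor involving $e$ has $|\beta|>3$.

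We take a factor involving $e$ of highest order in $L^2$. All other factors are $O(\dot\tau)$, by \eqref{point} and $u_a=\cO(\dot\tau)$. With Lemma \ref{lem:approx} we get
\begin{equation}\label{interior}
\|Q_\alpha\|_{L^2(D_t)}\le C\dot\tau\mathcal E,\qquad
\|Z^\alpha\mathcal R\|_{L^2(D_t)}\le C\ep t^{-2},\qquad
|\pa_t\mathcal A|\le C\dot\tau .
\end{equation}

\smallskip
\noindent{\bf (Boundary terms)} Multiply the equation for $z$ by $\pa_tz$ and integrate over $D_t$. The outer boundary contributes nothing, because $z=0$ for $\sigma\ge R$. On $\{\varrho=0\}$ put
\[
\nu=\nabla\varrho=\omega-r^{-1}\nabla_\omega h,\qquad V=-\pa_t\varrho=1+\dot\tau h_\tau+at^{-2}.
\]
For large $t_0$ we have $V>0$. The contribution of $\{\varrho=0\}$ to the time derivative of the energy is the integral of $|\nu|^{-1}$ times
\[
-\frac V2\Big(|\pa_tz|^2+\mathcal A[\nabla z,\nabla z]\Big)-\mathcal A[\nabla z,\pa_tz\otimes\nu].
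\]
By the Cauchy--Schwarz inequality for the positive form $\mathcal A$, this is nonpositive provided that $\lambda(\nabla u,\nu)\le V^2$.

Now $|\nu-\omega|\le Ct^{-1}$ and $|\nu|^2\le1+Ct^{-2}$. By Lemma \ref{lem:approx} and \eqref{point}, on $\{\varrho=0\}$ we have
\[
\nabla u=\dot\tau\phi_\sigma(\tau,h,\omega)E+O\big((\theta+at^{-1})\dot\tau+t^{-2}\big).
\]
So Lemma \ref{lem:alg} {\bf (iii)} gives a constant $C_1$, independent of $a$ and $\theta$, such that
\[
\lambda(\nabla u,\nu)\le1+2\kappa\dot\tau\phi_\sigma(\tau,h,\omega)+C_1(\theta+at^{-1})\dot\tau+C_1t^{-2}.
\]
On the other hand, \eqref{fast} gives
\[
V^2\ge1+2\kappa\dot\tau\phi_\sigma(\tau,h,\omega)+2\mu_0\dot\tau+2at^{-2}.
\]
Fix $a=C_1$ and $\theta=\min\{1,\mu_0/C_1\}$, and take $t_0\ge C_1^2/\mu_0$. Then $\lambda(\nabla u,\nu)\le V^2$.

\smallskip
\noindent{\bf (Conclusion)} By \eqref{interior} and the sign of the boundary terms,
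\[
(\mathcal E^2)'\le C\dot\tau\mathcal E^2+C\ep t^{-2}\mathcal E .
\]
Since $\int_{t_0}^{t_1}\dot\tau\,dt=\tau_1$, Gronwall's lemma gives $\mathcal E\le C\ep/t_0$ on $[t_0,t']$. For large $t_0$ this is less than $\theta\ep/2$, so by continuity we may take $t'=t_1$. The bound for $\|e\|_{L^2(D)}$ follows from \eqref{sob}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Suppose that the upper limit in the theorem, possibly infinite, is larger than $\tau_*$. By Sard's theorem we can choose $\tau_1$ strictly between the two so that $1/\tau_1$ is a regular value of $\Lambda$ on $\R\times S^{N-1}$. Then, for every fixed $t_0$, there are arbitrarily small $\ep$ for which a small solution exists on $[0,t_1]$.

\smallskip
\noindent{\bf (Choice of a point)} Since $0<1/\tau_1<\sup\Lambda$ and $\Lambda=0$ for $y\ge R$, there is a largest number $y_0$ with
\[
\max_\omega\Lambda(y_0,\omega)\ge1/\tau_1,
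\]
and $y_0<R$. Equality holds by continuity. Let $\omega_0$ be a point where the maximum is attained. The angular gradient of $\Lambda$ vanishes at $(y_0,\omega_0)$, and $1/\tau_1$ is a regular value. Hence
\begin{equation}\label{fold}
\tau_1\Lambda(y_0,\omega_0)=1,\qquad\pa_y\Lambda(y_0,\omega_0)\neq0 .
\end{equation}
Every $y_*\in(y_0,R)$ satisfies \eqref{adm}.

\smallskip
\noindent{\bf (The Hopf--Lax bound)} Take $y_0<y_*<y_1<y_2<R$ and any $\bar y\in\R$. Define $b$ by
\[
\bar y+\kappa b\tau_1=X(\tau_1,y_2,\omega_0).
\]
Since $X(\tau_1,y_2,\omega_0)>X(\tau_1,y_1,\omega_0)$, every $\chi\ge0$ supported close enough to $(\bar y,\omega_0)$ satisfies
\[
y+\kappa b\tau_1>X(\tau_1,y_1,\omega)\qquad\text{for }(y,\omega)\in\supp\chi .
\]
Fix such a $\chi$ with $\iint\chi=1$. Then $\psi(\cdot,t_1)$ is supported in $\{\sigma>X(\tau_1,y_1,\omega)\}$, where Lemma \ref{lem:ahead} applies.

The $L^2$ norms of $\nabla\psi$ and $\pa_t\nabla\psi$ over $D$ are bounded. So we may replace $u$ by $u_a$ in $Y(t_1)$ with an error $O(\ep/t_0)$. By Lemma \ref{lem:wave},
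\begin{align*}
\ep^{-1}Y(t_1)&=\iint\Big(-\phi_\sigma(\tau_1,\sigma,\omega)\,\Theta_y(\sigma-\kappa b\tau_1,\omega)\\
&\qquad\qquad+\phi(\tau_1,\sigma,\omega)\,\chi(\sigma-\kappa b\tau_1,\omega)\Big)\,d\sigma\,d\omega+O(t_0^{-1})\\
&=2\iint\phi(\tau_1,y+\kappa b\tau_1,\omega)\,\chi(y,\omega)\,dy\,d\omega+O(t_0^{-1}).
\end{align*}
There are no boundary terms in the integration by parts, because $\phi=0$ for $\sigma\ge R$ and $\Theta_y=0$ behind the support of $\chi$. In the same way, Proposition \ref{prop:solve} {\bf (ii)} and Lemma \ref{lem:free} give
\[
\ep^{-1}Y(t_0)=2\iint\phi_0\,\chi\,dy\,d\omega+O(t_0^{-1})
\]
when $\ep$ is small enough in terms of $t_0$.

For each large $t_0$, insert these two formulas into Lemma \ref{lem:ineq}, using one sufficiently small $\ep$ for which the solution exists on $[0,t_1]$. Letting $t_0\to\infty$, we find
\[
\iint\phi(\tau_1,y+\kappa b\tau_1,\omega)\,\chi\,dy\,d\omega\le\iint\phi_0\,\chi\,dy\,d\omega+\frac{\kappa b^2\tau_1}{2}.
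\]
Now shrink the support of $\chi$ to the point $(\bar y,\omega_0)$. By \eqref{phi} and the definition of $b$,
\begin{equation}\label{HL}
\phi_0(y_2,\omega_0)+\frac{\kappa\tau_1}{2}w_0(y_2,\omega_0)^2
\le\phi_0(\bar y,\omega_0)+\frac{\big(X(\tau_1,y_2,\omega_0)-\bar y\big)^2}{2\kappa\tau_1}.
\end{equation}
This holds for all $y_2\in(y_0,R)$ and all $\bar y\in\R$.

\smallskip
\noindent{\bf (The contradiction)} Put $\sigma_0=X(\tau_1,y_0,\omega_0)$ and
\[
J(y)=\phi_0(y,\omega_0)+\frac{(\sigma_0-y)^2}{2\kappa\tau_1}.
\]
Letting $y_2\downarrow y_0$ in \eqref{HL}, we obtain $J(y_0)\le J(\bar y)$ for all $\bar y$. However,
\[
J'(y)=\frac{X(\tau_1,y,\omega_0)-\sigma_0}{\kappa\tau_1},\qquad
J''(y)=\frac{1-\tau_1\Lambda(y,\omega_0)}{\kappa\tau_1}.
\]
By \eqref{fold}, $J'(y_0)=J''(y_0)=0$, while
\[
J'''(y_0)=-\kappa^{-1}\pa_y\Lambda(y_0,\omega_0)\neq0 .
\]
So $y_0$ is not a minimum point of $J$, which is a contradiction. This proves the two upper bounds. In particular $\lifespan(u_\ep)$ is finite for all sufficiently small $\ep$.
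\end{proof}

\begin{remark}
The two estimates for $u$ use different hypotheses. Lemma \ref{lem:ineq} rests on the smallness of the strain, the conservation laws and the support of $u$. Lemma \ref{lem:ahead} rests on smoothness, which prevents the part of the wave that has already broken from influencing the region $D_t$. A shock would overtake the boundary of $D_t$ before the slow time $\tau_1$, and the test function detects this.
\end{remark}

\end{document}
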